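\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Area minimizing surfaces of infinite genus with smooth boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Area can be minimized among the surfaces of genus at most $p$ spanning a Jordan curve, or among all integral currents spanning it. For smooth curves in $\R^3$ the two minima agree once $p$ is large. We show that this fails in Euclidean $\R^4$. We construct a $C^\infty$ Jordan curve for which every additional handle strictly lowers the least area, and whose unique minimizing current is an embedded complex curve of infinite genus. De Lellis, De Philippis and Hirsch had obtained infinite topology for a perturbed metric and left the Euclidean case open. The handles can be made to accumulate on a set of Hausdorff dimension one. Alternatively, the curve can be taken in any Gevrey class of order $s>2$. Both refinements are optimal among complex curves.
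\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
There are two classical ways of spanning a Jordan curve $\Gamma\subset\R^n$ by a surface of least area. In the Plateau--Douglas problem one bounds the genus and minimizes among parametrized surfaces. This approach was developed by Douglas \cite{Dou39}, Courant \cite{Cou40}, Jost \cite{Jos85} and Tomi--Tromba \cite{TT88}, and was extended to metric spaces by Fitzi--Wenger \cite{FW}. In the approach of Federer--Fleming \cite{FF60} one minimizes among integral currents and imposes no topological restriction. It is natural to ask whether the second problem reduces to the first: does a minimizing current have finite genus?

Fleming \cite{Fle56} showed that the answer is negative for rectifiable curves. For smooth curves in $\R^3$ it is positive, by the boundary regularity theorem of Hardt--Simon \cite{HS79}. In higher codimension a minimizing current is a branched minimal surface away from $\Gamma$, see \cite{Cha88}, so infinite topology can only arise at the boundary. It does not arise when $\Gamma$ is smooth and lies on the boundary of a uniformly convex set \cite{All75}. White \cite{Whi97} conjectured that it does not arise when $\Gamma$ is real analytic.

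For general smooth curves, De Lellis--De Philippis--Hirsch--Massaccesi \cite{DDHM} proved that the regular boundary points are dense, and constructed examples in which the singular ones accumulate. Building on these examples, De Lellis--De Philippis--Hirsch \cite{DDH} found a smooth curve in $\R^4$ whose minimizer has infinite topology. Their construction changes the ambient metric, which becomes a small almost K\"ahler perturbation of the Euclidean one. Whether the same can happen in Euclidean space is left open there, see also the survey \cite{DL22}. To our knowledge the question has remained open.

In this paper we answer it. We also describe exactly where the handles of a complex curve with smooth boundary can accumulate, and how regular its boundary can then be. White's conjecture is not decided by our results.

\subsection{Statement of results}
Throughout, a smooth Jordan curve is the oriented image of a $C^\infty$ embedding of a circle. Let $\Gamma\subset\R^n$ be such a curve and let $M$ be a compact, connected, orientable surface with one boundary component. We write $\Lambda(M,\Gamma)$ for the set of maps $u\in W^{1,2}(M,\R^n)$ whose trace is a continuous, weakly monotone parametrization of $\Gamma$. Put
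$$a_p(\Gamma):=\inf\{\Area(u): u\in\Lambda(M,\Gamma),\ M \text{ of genus at most } p\},$$
and let $m(\Gamma)$ be the least mass of an integral current with boundary $\cur{\Gamma}$. The \emph{Douglas condition} for $p\geq1$ is the strict inequality $a_p(\Gamma)<a_{p-1}(\Gamma)$. We identify $\R^4$ with $\C^2$.

\begin{defn}\label{def:bounds}
A smooth Jordan curve $\Gamma\subset\C^2$ bounds the complex curve $V$ if $V$ is a bounded, connected, closed, one-dimensional complex submanifold of $\C^2\setminus\Gamma$ of finite area and $\partial\cur{V}=\cur{\Gamma}$. A point of $\Gamma$ is regular if, near this point, $V\cup\Gamma$ is a smooth embedded surface with boundary $\Gamma$. Otherwise it is singular.
\end{defn}

The genus of an open surface is the supremum of the genera of its compact subsurfaces.

\begin{thm}\label{thm:main}
There is a smooth Jordan curve $\Gamma$ in Euclidean $\R^4$ with the following properties.
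\begin{enumerate}
\item[(i)] $\Gamma$ bounds a complex curve $V$ of infinite genus, and $\cur{V}$ is the only integral current of least mass with boundary $\cur{\Gamma}$.
\item[(ii)] The Douglas condition holds for every $p\geq1$. More precisely,
$$a_0(\Gamma)>a_1(\Gamma)>a_2(\Gamma)>\dots\qquad\text{and}\qquad \lim_{p\to\infty}a_p(\Gamma)=m(\Gamma).$$
\end{enumerate}
Both statements remain true when $\Gamma$ is viewed as a curve in $\R^n$, $n\geq4$.
\end{thm}

Thus, for every $p$, the curve $\Gamma$ spans a branched minimal surface of genus exactly $p$ which solves the Plateau--Douglas problem, and none of these surfaces is mass minimizing. Each inequality in (ii) persists under small perturbations of $\Gamma$, see Lemma~\ref{lem:cont}. Approximating $\Gamma$ by real analytic curves, one sees that a genus bound as conjectured by White cannot be locally uniform in the $C^\infty$ topology.

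The next result locates the handles. A compact subset $E$ of a smooth Jordan curve is a \emph{Carleson set} if it is empty or if $\log\dist(\cdot,E)$ is integrable along the curve.

\begin{thm}\label{thm:sing}
Let $E\subset\{e^{i\theta}:|\theta|\leq\frac12\}$ be a non-empty Carleson subset of the unit circle. The curve in Theorem~\ref{thm:main} can be chosen so that its singular set is a biLipschitz image of $E$ and $V$ has infinite genus in every neighborhood of every singular point. In particular, the handles can accumulate on a set of Hausdorff dimension one.
\end{thm}

A boundary singularity may also be caused by two smooth sheets that touch each other. In \cite{DDHM} such points are said to be of crossing type, and it is suggested that the remaining, genuine, boundary singularities of a $d$--dimensional minimizer have dimension at most $d-2$. All singular points in Theorem~\ref{thm:sing} are genuine, so this bound fails for $d=2$.

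A function belongs to the Gevrey class $G^s$ if its $j$--th derivative is bounded by $C^{j+1}(j!)^s$ for some $C$ and all $j$. The class $G^1$ consists of the real analytic functions.

\begin{thm}\label{thm:gevrey}
For every $s>2$ the curve in Theorem~\ref{thm:main} can be chosen to have a regular parametrization of class $G^s$.
\end{thm}

Among complex curves, neither of the last two theorems can be improved.

\begin{thm}\label{thm:sharp}
Suppose that a smooth Jordan curve $\Gamma\subset\C^2$ bounds a complex curve $V$. Then the singular set is a Carleson subset of $\Gamma$. If $\Gamma$ has a regular parametrization of class $G^2$, then every point of $\Gamma$ has a neighborhood in which $V$ has finite genus.
\end{thm}

This refines the theorem of Harvey--Lawson \cite{HL75} that the singular set has measure zero, and the proof follows their method.

\subsection{Elements of proof}
We rely on the compactness principle behind \cite{FW}. There the conformal structure of the domain is one of the unknowns. It can degenerate only by pinching a curve, and cutting along such a curve lowers the topological type at a small cost in area. As a result, $a_p(\Gamma)$ is attained whether or not the Douglas condition holds.

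This turns topology into an inequality. If $\Gamma$ bounds a complex curve of genus $k$, then a surface realizing $a_{k-1}(\Gamma)$ cannot be holomorphic, and so $a_{k-1}(\Gamma)>m(\Gamma)$, see Proposition~\ref{prop:gap}. Unlike the complex curve itself, the inequality survives all small perturbations of $\Gamma$.

We then run the degeneration backwards. We open a handle while moving the boundary arbitrarily little in $C^\infty$, and repeat this infinitely often. Adding handles one after the other is also the scheme of Fleming's example \cite{Fle56}. The use of a holomorphic function vanishing to infinite order at the boundary is taken from \cite{DDHM} and \cite{DDH}.

The difficulty is to keep the surface holomorphic. The handles join two sheets over the unit disc. Near the point where they accumulate, one sheet must end on $\Gamma$ while the other continues across the unit circle. Our observation is that this continuation costs nothing. The difference of the two sheets is a square root $y$ of a holomorphic function. If $y$ is smooth on the circle, it splits there as $g^++g^-$, with $g^+$ holomorphic inside and $g^-$ holomorphic outside. The sheet $y-g^+$ then continues as $g^-$, whereas the sheet $-y-g^+$ supplies the boundary. This reverses the way in which Cauchy integrals are used in \cite{HL75}.

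\section{Preliminaries}

\subsection{Basic notation}\label{sec:notation}
Let $D\subset\C$ be the open unit disc and $\T=\partial D$. Points of $\C^2$ are written $(z,w)$. The space $A^\infty$ consists of the holomorphic functions on $D$ which are smooth on $\overline D$. A smooth function is \emph{flat} at a point if it vanishes there with all its derivatives.

We use the following theorem of Taylor--Williams \cite{TW70} and Novinger \cite{Nov71}, which extends a result of Carleson \cite{Car52}.

\begin{thm}\label{thm:outer}
For every Carleson set $E\subset\T$ there is $F\in A^\infty$ which is flat at every point of $E$ and has no zeros in $\overline D\setminus E$.
\end{thm}

For $E=\{1\}$ one can take $F(z)=\exp(-(1-z)^{-\alpha})$ with $0<\alpha<1$. Only this case is needed for Theorems~\ref{thm:main} and \ref{thm:gevrey}.

A compact null set is a Carleson set exactly when the lengths $\ell_j$ of its complementary arcs satisfy $\sum\ell_j\log(1/\ell_j)<\infty$. This holds for the symmetric Cantor set $C_n\subset[0,1]$ of dimension $1-1/n$. If $\delta_n>0$ decreases fast enough, it also holds for $\{0\}\cup\bigcup_{n\geq2}(2^{-n}+\delta_nC_n)$. Hence there are Carleson sets of Hausdorff dimension one as in Theorem~\ref{thm:sing}.

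\subsection{Surfaces of bounded genus}
The following is the Euclidean case of \cite[Theorem 1.2]{FW}, for a single boundary curve.

\begin{thm}\label{thm:FW}
Let $\Gamma\subset\R^n$ be a smooth Jordan curve and $p\geq0$. There are a surface $M$ of genus at most $p$, a Riemannian metric on $M$ with geodesic boundary, and a weakly conformal map $u\in\Lambda(M,\Gamma)$ such that $\Area(u)=a_p(\Gamma)$.
\end{thm}

Being conformal and area minimizing, $u$ minimizes the Dirichlet energy for its trace. It is therefore harmonic and continuous on $M$. A conformal harmonic map which is continuous up to the boundary and sends the boundary to a smooth curve is smooth up to the boundary \cite{HH70}. So $u$ is smooth on all of $M$.

\begin{lem}\label{lem:cont}
Let $\gamma_j$ and $\gamma$ be smooth embeddings of a circle into $\R^n$, with images $\Gamma_j$ and $\Gamma$. If $\gamma_j\to\gamma$ in $C^1$, then $a_p(\Gamma_j)\to a_p(\Gamma)$ for every $p$.
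\end{lem}

\begin{proof}
Since $\gamma$ is biLipschitz, the map $\gamma(\theta)\mapsto\gamma_j(\theta)-\gamma(\theta)$ is $\varepsilon_j$--Lipschitz on $\Gamma$ with $\varepsilon_j\to0$. Extend it to an $\varepsilon_j$--Lipschitz map $\psi_j\colon\R^n\to\R^n$. For large $j$, the map $\mathrm{id}+\psi_j$ is a $(1-\varepsilon_j)^{-1}$--biLipschitz homeomorphism carrying $\Gamma$ to $\Gamma_j$. Composition with it is a bijection $\Lambda(M,\Gamma)\to\Lambda(M,\Gamma_j)$ which changes areas by a factor of at most $(1-\varepsilon_j)^{-2}$.
\end{proof}

\subsection{Currents and complex curves}
Integral currents are understood to have compact support. Let $\omega=d\lambda$ be the K\"ahler form of $\C^2$. By Wirtinger's inequality, $\omega$ is at most $1$ on every oriented unit $2$--plane, with equality exactly on the complex lines with their natural orientation.

We also use the structure theorem of Harvey--Shiffman \cite{HSh74}, in the form proved by Alexander \cite{Ale97}. It states that a closed rectifiable $2$--current in $\C^2$ whose tangent planes are almost everywhere complex lines is a locally finite integer combination of complex analytic curves.

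\begin{lem}\label{lem:unique}
If $\Gamma$ bounds the complex curve $V$, then $m(\Gamma)=\hm^2(V)=\int_\Gamma\lambda$, and $\cur V$ is the only integral current of this mass with boundary $\cur\Gamma$.
\end{lem}

\begin{proof}
If $\partial S=\cur\Gamma$, then $\mass(S)\geq S(\omega)=\int_\Gamma\lambda=\cur V(\omega)=\hm^2(V)$. In the case of equality, the tangent planes of $S$ are almost everywhere complex lines. The structure theorem then applies to the compactly supported cycle $S-\cur V$. As $\C^2$ contains no compact analytic curve, this cycle is zero.
\end{proof}

\section{A lower bound for the area in small genus}

\begin{prop}\label{prop:gap}
Suppose that $\Gamma$ bounds the complex curve $V$. Then $a_p(\Gamma)\geq m(\Gamma)$ for all $p$, and the inequality is strict whenever $p$ is smaller than the genus of $V$.
\end{prop}

\begin{proof}
Let $u\colon M\to\C^2$ be the smooth conformal minimizer from Theorem~\ref{thm:FW}. Orient $M$ so that $u\colon\partial M\to\Gamma$ has degree one. By Stokes' theorem,
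$$a_p(\Gamma)=\Area(u)\geq\int_Mu^*\omega=\int_\Gamma\lambda=m(\Gamma).$$

Assume that equality holds. Then $u^*\omega$ is the area form of $u$, and since $u$ is conformal it is holomorphic. The current $u_\#\cur M$ has boundary $\cur\Gamma$ and mass at most $m(\Gamma)$. So $u_\#\cur M=\cur V$ by Lemma~\ref{lem:unique}.

If $\varphi\geq0$ is a smooth function supported outside the closed set $V\cup\Gamma$, then $\int_M(\varphi\circ u)\,u^*\omega=\cur V(\varphi\omega)=0$. Since $u^*\omega$ is positive almost everywhere, $u(M)\subset V\cup\Gamma$.

The set $W:=u^{-1}(\C^2\setminus\Gamma)$ is open in the interior of $M$. The map $u\colon W\to V$ is proper, holomorphic and non-constant on each component. It is thus a branched covering, of some degree $d$, and $u_\#\cur M=d\cur V$ in $\C^2\setminus\Gamma$. Hence $d=1$ and $V$ is biholomorphic to $W\subset M$. In particular, the genus of $V$ is at most $p$.
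\end{proof}

\section{Complex curves from square roots on the circle}\label{sec:curves}

Fix a set $E$ as in Theorem~\ref{thm:sing} and a function $F$ as in Theorem~\ref{thm:outer}. Fix also smooth functions $\beta,\chi\colon\R\to[0,1]$ such that $\beta>0$ exactly on $(-1,1)$, while $\chi=1$ on $[-2,2]$ and $\chi=0$ outside $[-3,3]$. Put
$$\Omega:=\{re^{i\theta}:|\theta|\leq1,\ 1\leq r\leq1+\beta(\theta)\}.$$

\begin{defn}
A function $H\in C^\infty(\T)$ is admissible if its zero set is $E$ and $H^2$ is the restriction to $\T$ of a function $\Delta\in A^\infty$ such that all zeros of $z\Delta(z)$ in $D$ are simple.
\end{defn}

Let $H$ be admissible. Splitting a Fourier series into its non-negative and negative frequencies, we write
$$\chi(\theta)\,e^{i\theta/2}H(e^{i\theta})=g^+(e^{i\theta})+g^-(e^{i\theta}),\qquad|\theta|\leq\pi.$$
Here $g^+\in A^\infty$, and $g^-$ is smooth on $\{|z|\geq1\}$ and holomorphic on $\{|z|>1\}$. Define the compact set
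$$K:=\{(z,w):|z|\leq1,\ (w+g^+(z))^2=z\Delta(z)\}\ \cup\ \{(z,g^-(z)):z\in\Omega\}.$$
The part of $K$ over $\T$ is the image of the smooth curve
$$\sigma(\theta):=\bigl(e^{i\theta},\,e^{i\theta/2}H(e^{i\theta})-g^+(e^{i\theta})\bigr),\qquad\theta\in\R/4\pi\Z.$$
Note that $\sigma(\theta)=\sigma(\theta+2\pi)$ if and only if $e^{i\theta}\in E$. The choice of $g^\pm$ gives
\begin{equation}\label{eq:match}
\sigma(\theta)=\bigl(e^{i\theta},g^-(e^{i\theta})\bigr)\qquad\text{for }|\theta|\leq2.
\end{equation}
We push one of the two passes of $\sigma$ over $E$ outwards. With $z_\theta:=(1+\beta(\theta))e^{i\theta}$, define $\gamma\colon\R/4\pi\Z\to\C^2$ by
$$\gamma(\theta):=\begin{cases}(z_\theta,g^-(z_\theta))&\text{if }|\theta|\leq2,\\ \sigma(\theta)&\text{if }1\leq|\theta|\leq2\pi.\end{cases}$$
By \eqref{eq:match} the two formulas agree where both apply, so $\gamma$ is smooth. Let $\Gamma$ be its image and $V:=K\setminus\Gamma$. We add the subscript $H$ when needed. The functions $g^\pm$ depend linearly and continuously on $H$ in the $C^\infty$ topologies. Hence $H\mapsto\gamma_H$ is continuous in these topologies.

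For $e\in E$ put $x_e:=(e,-g^+(e))$. This point lies on $\Gamma$, and $e\mapsto x_e$ is biLipschitz.

\begin{lem}\label{lem:curve}
For admissible $H$, the map $\gamma$ is an embedding and $V$ is a connected, closed complex submanifold of $\C^2\setminus\Gamma$. Near every point of $\Gamma\setminus\{x_e:e\in E\}$, the set $K=V\cup\Gamma$ is a smooth embedded surface with boundary $\Gamma$.
\end{lem}

\begin{proof}
The first coordinate of $\gamma(\theta)$ has argument $\theta$. So $\gamma$ is an immersion, and a double point can only have the form $\gamma(\theta)=\gamma(\theta+2\pi)$ with $|\theta|\leq\pi$. Comparing moduli gives $\beta(\theta)=0$. Then $e^{i\theta}\notin E$ and $\gamma(\theta)=\sigma(\theta)\neq\sigma(\theta+2\pi)=\gamma(\theta+2\pi)$. Hence $\gamma$ is an embedding.

Over $D$, the set $K$ is a complex submanifold because $z\Delta(z)$ has simple zeros. It is a connected double cover of $D$, since it is branched over $0$. Over $\{|z|>1\}$ it is the graph of $g^-$ on $\Omega\setminus\T$, whose boundary there is the corresponding part of $\Gamma$. Over a point $e\in E$ it consists of $x_e$ alone.

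It remains to consider a point $\sigma(\theta_0)$ with $z_0:=e^{i\theta_0}\notin E$. Near $z_0$ in $\overline D$, the function $z\Delta(z)$ has two distinct smooth square roots. So near $\sigma(\theta_0)$ the part of $K$ over $\overline D$ is the graph of a function $f$ which is smooth on $\overline D$ and holomorphic on $D$.

If $\theta_0\notin[-1,1]$ modulo $4\pi$, this graph is all of $K$ near $\sigma(\theta_0)$, and its boundary is $\Gamma$. If $\theta_0\in[-1,1]$, then $f=g^-$ on $\T$ near $z_0$ by \eqref{eq:match}. By Morera's theorem $f$ and $g^-$ together define a holomorphic function in a full neighborhood of $z_0$. Near $\sigma(\theta_0)$, the set $K$ is the graph of this function over $\{re^{i\theta}:r\leq1+\beta(\theta)\}$. Thus $\sigma(\theta_0)$ is an interior point if $|\theta_0|<1$ and a smooth boundary point if $|\theta_0|=1$. The interior points just found join the two parts of $V$, so $V$ is connected.
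\end{proof}

We say that $H$ has \emph{type $k$} if $H=F\rho$ on $\T$, where $\rho\in C^\infty(\T)$ and $\rho^2$ is the restriction of a rational function $R$ with the following properties. It has no poles in $\overline D$ and exactly $2k$ zeros in $\overline D$, and these zeros are simple and lie in $D\setminus\{0\}$. Such an $H$ is admissible, with $\Delta=F^2R$, and it is flat on $E$.

\begin{prop}\label{prop:finite}
If $H$ has type $k$, then $\Gamma$ bounds $V$ and $a_k(\Gamma)=m(\Gamma)$. If $k\geq1$, then moreover $a_k(\Gamma)<a_{k-1}(\Gamma)$.
\end{prop}

\begin{proof}
The surface $\Sigma_0:=\{(z,y)\in\overline D\times\C:y^2=zR(z)\}$ is a double cover of $\overline D$ with $2k+1$ branch points. It has genus $k$ and one boundary component, parametrized by
$$\theta\mapsto(e^{i\theta},e^{i\theta/2}\rho(e^{i\theta})),\qquad\theta\in\R/4\pi\Z.$$
Attach $\Omega$ to $\Sigma_0$ along the arc $|\theta|\leq1$, using $z$ as a coordinate. The result is a compact Riemann surface $\Sigma$ of genus $k$ with smooth connected boundary. Define $X\colon\Sigma\to\C^2$ by
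$$X=(z,F(z)y-g^+(z))\ \text{ on }\Sigma_0,\qquad X=(z,g^-(z))\ \text{ on }\Omega.$$
By \eqref{eq:match} and Morera's theorem, $X$ is holomorphic across the arc and near its endpoints. So $X$ is holomorphic in the interior of $\Sigma$ and smooth up to the boundary, where it equals $\gamma$.

Since $F$ has no zeros in $D$, the map $X$ is a bijection from the part of $\Sigma$ with $|z|\neq1$ onto the corresponding part of $K$. Therefore $X_\#\cur\Sigma=\cur V$, and $\Gamma$ bounds $V$ by Stokes' theorem and Lemma~\ref{lem:curve}. Moreover,
$$a_k(\Gamma)\leq\Area(X)=\hm^2(V)=m(\Gamma).$$
As $V$ contains a copy of the interior of $\Sigma_0$, its genus is at least $k$. Proposition~\ref{prop:gap} now gives both assertions.
\end{proof}

\begin{prop}\label{prop:limit}
Let $H_k$ have type $k$ and converge in $C^\infty(\T)$ to an admissible function $H$. Then $\Gamma_H$ bounds $V_H$, and $m(\Gamma_{H_k})\to m(\Gamma_H)$.
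\end{prop}

\begin{proof}
We use the index $k$ for the objects built from $H_k$ and no index for those built from $H$. We have $\gamma_k\to\gamma$ smoothly and $g_k^\pm\to g^\pm$ uniformly. By the maximum principle, $\Delta_k\to\Delta$ uniformly on $\overline D$. The currents $\cur{V_k}$ have uniformly bounded supports, and their masses $\int_{\Gamma_k}\lambda$ converge to $\int_\Gamma\lambda$. By the Federer--Fleming compactness theorem, a subsequence converges to an integral current $T$ with $\partial T=\cur\Gamma$. The support of $T$ lies in $K$.

Let $N:=\Gamma\cup\{|z|=1\}$. Locally outside $N$, the curves $V_k$ are graphs or zero sets of holomorphic functions which converge to a regular defining function of $V$. Hence $T=\cur V$ outside $N$. The set $K\cap N$ is the union of the smooth curves $\gamma$ and $\sigma$, so it is $\hm^2$--null and carries no mass of either current. Thus $T=\cur V$. Together with Lemma~\ref{lem:curve} this shows that $\Gamma$ bounds $V$. The convergence of the minima follows from Lemma~\ref{lem:unique}.
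\end{proof}

\section{Opening a handle at a flat point}

Put $S:=[-2,-1]\cup\{1\}$ and let
$$\rho(\xi):=\frac{\sqrt{(\xi+1)(\xi+2)}}{\xi-1}$$
be the branch which is holomorphic on $\C\setminus S$ and tends to $1$ at infinity. For $e\in\T$ and $0<t\leq\frac1{10}$ define $\rho_{e,t}(z):=\rho\bigl((z/e-1)/t\bigr)$. Its square is the rational function
$$R_{e,t}(z)=\frac{(z-(1-t)e)\,(z-(1-2t)e)}{(z-(1+t)e)^2},$$
which has two simple zeros in $D$ and no pole in $\overline D$. For $0<\eta\leq\frac1{100}$ put
$$U_{e,\eta}:=\bigl\{z\in\C:\bigl||z|-1\bigr|<\eta|z-e|\bigr\}.$$
This set contains the disc of radius $\frac\eta2|z-e|$ around every $z\in\T\setminus\{e\}$.

\begin{lem}\label{lem:factor}
The function $\rho_{e,t}$ is holomorphic on $U_{e,\eta}$ and near $e$. There is an absolute constant $C_0$ such that
\begin{equation}\label{eq:factor}
|\rho_{e,t}(z)-1|\leq\frac{C_0\,t}{|z-e|}\qquad\text{for all }z\in U_{e,\eta}.
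\end{equation}
\end{lem}

\begin{proof}
We may assume $e=1$. Let $z\in U_{1,\eta}$ and $\xi=(z-1)/t$. Then $|z|\leq2$, and the identity $2\re(z-1)=|z|^2-1-|z-1|^2$ yields
$$|\re\xi|\leq\tfrac32\eta|\xi|+\tfrac12t|\xi|^2.$$
If $|\xi|\leq3$, the right side is smaller than $\frac12$. So in every case $\dist(\xi,S)\geq\frac12$. On the set of such $\xi$ the function $\rho-1$ is bounded and is $O(1/|\xi|)$ at infinity. This gives \eqref{eq:factor}. The point $z=1$ corresponds to $\xi=0\notin S$.
\end{proof}

\begin{prop}\label{prop:handle}
Let $H$ have type $k$ and let $e\in E$. For all sufficiently small $t$ the function $H\rho_{e,t}$ has type $k+1$. Moreover, $H\rho_{e,t}\to H$ in $C^\infty(\T)$ as $t\to0$.
\end{prop}

\begin{proof}
For small $t$, the zeros of $R_{e,t}$ differ from $0$ and from the finitely many zeros in $D$ of the rational function belonging to $H$. This proves the first claim. By \eqref{eq:factor} and Cauchy's estimates, the $j$--th derivative of $\rho_{e,t}-1$ is bounded on $\T\setminus\{e\}$ by $C_jt\,|z-e|^{-j-1}$. Since $H$ is flat at $e$, the Leibniz rule shows that $H(\rho_{e,t}-1)$ is $O(t)$ in every $C^j$ norm.
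\end{proof}

As $t\to0$, the two new branch points collide and the conformal structure of $\Sigma$ degenerates. The boundary curves nevertheless converge smoothly.

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:sing}]
Let $E$, $F$, $\beta$ and $\chi$ be as in Section~\ref{sec:curves}. Choose a sequence $(e_k)_{k\geq1}$ in $E$ which visits every non-empty relatively open subset of $E$ infinitely often. Fix a complete metric inducing the topology of $C^\infty(\T)$.

Let $H_0:=F|_\T$, which has type $0$, and let $\mathcal B_0$ be the closed unit ball around $H_0$. We construct inductively numbers $t_k\in(0,\frac1{10k}]$, functions $H_k:=H_{k-1}\rho_{e_k,t_k}$ of type $k$, and closed balls $\mathcal B_k\subset\mathcal B_{k-1}$ centered at $H_k$ and of radius at most $1/k$, such that:
\begin{enumerate}
\item[(a)] $|R_{e_k,t_k}(z)-1|\leq2^{-k}$ for all $z\in\overline D$ with $\dist(z,E)\geq1/k$.
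\item[(b)] Every admissible $H\in\mathcal B_k$ satisfies
$$a_k(\Gamma_H)<a_{k-1}(\Gamma_H)\qquad\text{and}\qquad|a_k(\Gamma_H)-m(\Gamma_{H_k})|<1/k.$$
\end{enumerate}
Suppose $H_{k-1}$ and $\mathcal B_{k-1}$ are given. By Proposition~\ref{prop:handle}, for every sufficiently small $t_k$ the function $H_k$ has type $k$ and lies in the interior of $\mathcal B_{k-1}$, and (a) holds. By Proposition~\ref{prop:finite},
$$m(\Gamma_{H_k})=a_k(\Gamma_{H_k})<a_{k-1}(\Gamma_{H_k}).$$
By Lemma~\ref{lem:cont}, the numbers $a_k(\Gamma_H)$ and $a_{k-1}(\Gamma_H)$ depend continuously on the admissible function $H$. So (b) holds for a sufficiently small ball $\mathcal B_k$. This completes the induction.

The sequence $(H_k)$ converges in $C^\infty(\T)$ to a function $H$ lying in all the balls $\mathcal B_k$. We check that $H$ is admissible. It vanishes on $E$. The functions $\Delta_k=F^2\prod_{j\leq k}R_{e_j,t_j}$ have boundary values $H_k^2$, so they converge to a function $\Delta\in A^\infty$ with boundary values $H^2$. By (a), the product $\prod_jR_{e_j,t_j}$ converges absolutely and locally uniformly on $\overline D\setminus E$. Hence the zeros of $\Delta$ in $\overline D\setminus E$ are exactly the points $(1-t_j)e_j$ and $(1-2t_j)e_j$. They lie in $D\setminus\{0\}$, and they are simple because each $H_k$ has type $k$. Thus $H$ is admissible.

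Put $\Gamma:=\Gamma_H$ and $V:=V_H$. By Lemma~\ref{lem:curve} and Proposition~\ref{prop:limit}, $\Gamma$ is a smooth Jordan curve which bounds $V$. By Lemma~\ref{lem:unique}, $\cur V$ is the unique minimizer. Since $H\in\mathcal B_k$ for all $k$, property (b) shows that the sequence $a_k(\Gamma)$ is strictly decreasing. Together with Proposition~\ref{prop:limit} it also shows that $a_k(\Gamma)\to m(\Gamma)$. This proves statement (ii) of Theorem~\ref{thm:main}.

Let $e\in E$ and $r>0$. By the choice of $(e_k)$, the function $\Delta$ has infinitely many simple zeros in the simply connected domain $D\cap\{|z-e|<r\}$. The part $V_r$ of $V$ over this domain is a double cover branched at these zeros. The preimage of a Jordan subdomain containing exactly $2j+1$ branch points has genus $j$, so $V_r$ has infinite genus. Since $\Delta(e)=0$, the sets $V_r$ shrink to $x_e$ as $r\to0$. Hence $V$ has infinite genus in every neighborhood of $x_e$, which completes the proof of (i).

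In particular, every point $x_e$ is singular. All other points of $\Gamma$ are regular by Lemma~\ref{lem:curve}. In view of the example in Section~\ref{sec:notation}, this proves Theorem~\ref{thm:sing}.

Finally, view $\Gamma$ as a curve in $\R^n$. The orthogonal projection onto $\R^4$ increases neither area nor mass, so $a_p(\Gamma)$ and $m(\Gamma)$ are unchanged. A minimizing current is supported in the convex hull of its boundary, and hence in $\R^4$. So uniqueness persists as well.
\end{proof}

\section{Gevrey curves and sharpness}

We use the standard facts that, for $s>1$, the class $G^s$ contains cut-off functions and is stable under products, reciprocals and composition. Moreover, a function on $\T$ is of class $G^s$ exactly when its Fourier coefficients are $O(\exp(-c|n|^{1/s}))$ for some $c>0$.

\begin{proof}[Proof of Theorem~\ref{thm:gevrey}]
Put $\alpha:=1/(s-1)\in(0,1)$. We carry out the construction of Section~\ref{sec:proofs} with $E=\{1\}$, with $F(z)=\exp(-(1-z)^{-\alpha})$, and with $\beta$ and $\chi$ of class $G^s$.

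On $U:=U_{1,\eta}$ we have $\re(1-z)\geq-\eta|1-z|$. If $\eta$ is so small that $\alpha(\frac\pi2+\arcsin\eta)<\frac\pi2$, then $F$ is holomorphic on $U$ and
$$|F(z)|\leq\exp(-2c|1-z|^{-\alpha})\qquad\text{on }U$$
for some $c>0$. In the induction each $t_k$ may be taken as small as we like. We require that $\sum_k(C_0t_k)^\alpha\leq\alpha c$. By \eqref{eq:factor} and the inequality $\log(1+x)\leq x^\alpha/\alpha$, the product $\prod_k\rho_{1,t_k}$ converges locally uniformly on $U$ and is bounded there by $\exp(c|1-z|^{-\alpha})$.

So $H$ extends holomorphically to $U$ with $|H(z)|\leq\exp(-c|1-z|^{-\alpha})$. For $z\in\T\setminus\{1\}$, Cauchy's estimates give
$$|H^{(j)}(z)|\leq j!\,\bigl(\tfrac\eta4|1-z|\bigr)^{-j}\exp\bigl(-\tfrac c2|1-z|^{-\alpha}\bigr)\leq C^{j+1}(j!)^{1+1/\alpha}.$$
Thus $H$ is of class $G^s$, and so is $\chi(\theta)e^{i\theta/2}H(e^{i\theta})$. By the decay of its Fourier coefficients, the derivatives of $g^+$ and $g^-$ satisfy $G^s$ bounds on $\{|z|\leq1\}$ and on $\{|z|\geq1\}$, respectively. Hence $\gamma$ is of class $G^s$.
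\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix $x\in\Gamma$. Almost every complex line through $x$ is not tangent to $\Gamma$ at $x$ and meets $\Gamma$ nowhere else. Choose complex affine coordinates in which $x=0$ and $\{z=0\}$ is such a line. Over a small disc $B$ around $0$ in the $z$--plane, $\Gamma$ is then the graph of a smooth function $\varphi$ on a smooth arc $A$. This arc divides $B$ into a left side $B^+$ and a right side $B^-$.

The projection $z$ is non-constant on $V$ and proper over $B^\pm$. So it is a branched covering there, of some degree $d^\pm\geq0$. For $z_0\in B^\pm$ let $w_1,\dots,w_{d^\pm}$ be the $w$--coordinates of the points over $z_0$, counted with multiplicity. The equation $\partial\cur V=\cur\Gamma$ and the residue theorem give
\begin{equation}\label{eq:cauchy}
P_n^\pm(z_0):=\sum_jw_j^n=\frac1{2\pi i}\int_\Gamma\frac{w^n\,dz}{z-z_0},\qquad n\geq0.
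\end{equation}
These Cauchy integrals extend smoothly to $A$ from either side, and $P_n^+-P_n^-=\varphi^n$ on $A$ by Plemelj's formula. By Newton's identities, the polynomials $Q^\pm:=\prod_j(w-w_j)$ have coefficients which are smooth up to $A$, and
\begin{equation}\label{eq:jump}
Q^+=(w-\varphi)\,Q^-\qquad\text{on }A.
\end{equation}

Let $\delta^\pm$ be the discriminant of $Q^\pm$, taken to be $1$ if $d^\pm\leq1$. It is holomorphic on $B^\pm$ and smooth up to $A$. It does not vanish identically, because a generic fiber consists of $d^\pm$ distinct points. Consequently $\log|\delta^\pm|$ is locally integrable on $A$. This follows from the corresponding fact for bounded holomorphic functions on $D$, since conformal maps of smooth domains are diffeomorphisms up to the boundary.

Suppose that $a\in A$ and $\delta^+(a)\neq0$. Near $a$ the roots of $Q^+$ are distinct smooth functions, and by \eqref{eq:jump} so are those of $Q^-$. One root of $Q^+$ has boundary values $\varphi$. The others stay away from $\varphi$ and continue holomorphically across $A$ as the roots of $Q^-$. The part of $V$ over $B\setminus A$ is dense in the part over $B$, so $(a,\varphi(a))$ is a regular point.

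Over $A$, the singular set therefore projects into the zero set $Z$ of $\delta^+|_A$. Locally we have $|\delta^+|\leq C\dist(\cdot,Z)$, so $\log\dist(\cdot,Z)$ is locally integrable on $A$ unless $Z$ is empty. As $\Gamma$ is compact, the singular set is a Carleson set.

Now let $\Gamma$ be of class $G^2$. Using a cut-off function of class $G^2$, we split the integral in \eqref{eq:cauchy} into a part which is holomorphic near $0$ and the Cauchy integral of a function $\psi$ of class $G^2$ with compact support in $A$. Integration by parts shows that the $j$--th derivative of the latter is the Cauchy integral of $d^j\psi/dz^j$, the derivatives being taken along $A$. This function has $C^1$ norm at most $C^{j+1}(j!)^2$. Hence the $j$--th derivatives of $P_n^\pm$, and with them those of $\delta^\pm$, satisfy bounds of the same form near $0$.

If $\delta^\pm$ were flat at $0$, Taylor's formula would give $|\delta^\pm(a)|\leq C^{j+1}j!\,|a|^j$ for all $j$ and all $a\in A$ near $0$. Optimizing in $j$ gives $|\delta^\pm(a)|\leq C\exp(-c/|a|)$, which contradicts the integrability of $\log|\delta^\pm|$. So $\delta^\pm$ has finite order at $0$. After shrinking $B$, it has no zeros in $(B^\pm\cup A)\setminus\{0\}$.

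The part of $V$ over $B\setminus\{0\}$ then consists of finitely many graphs over $B^+$ and $B^-$, glued along entire components of $A\setminus\{0\}$. It thus has finite genus. The fiber over $0$ is discrete in $V$ and does not affect the genus. So $V$ has finite genus in the neighborhood $B\times\C$ of $x$.
\end{proof}

\end{document}
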